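# Edge Coloring with few Colors under Deletions, without Recourse

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that a graph undergoing edge insertions and deletions can be edge colored with $(1+\varepsilon)\Delta$ colors without ever changing the color of an edge. Our algorithm is randomized and works against an oblivious adversary. It fails on any given insertion with probability $\exp(-\Omega_\varepsilon(\Delta))$, regardless of the number of vertices or updates. In particular, $(1+o(1))\Delta$ colors suffice with high probability for polynomially many updates when $\Delta=\omega(\log n)$. Earlier algorithms with this many colors either do not support deletions [Blikstad, Svensson, Vintan, Wajc; STOC'24] or recolor edges [Bhattacharya, Grandoni, Wajc; SODA'21]. To our knowledge, the best previous bound with deletions and without recoloring was the greedy bound $2\Delta-1$.

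The result extends to list coloring, where the failure probability is optimal up to the constant in the exponent, and to hypergraphs of bounded rank and small codegree.

As in the work of Blikstad ⓡ Maus ⓡ de Vos on online and distributed edge coloring, our analysis is governed by local martingales. We use such martingales to give each vertex a signal that almost always reports whether a color is free there. Signals computed from disjoint sets of edges are exactly independent, so errors do not build up over time.

## 1 Introduction

In dynamic edge coloring, edges are inserted into and deleted from a graph whose degrees never exceed $\Delta$, and the present edges must be properly colored at all times. The *recourse* of an algorithm is the number of edges it recolors per update. This paper is about algorithms *without recourse*: an edge receives its color upon insertion and keeps it until it is deleted.

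This is the classical routing problem for three-stage Clos networks [Clo53, Ben65]. There, edges are connections, colors are middle switches, and a connection in progress must not be rerouted.

**The greedy bound.** A new edge is adjacent to at most $2\Delta-2$ present edges, so $2\Delta-1$ colors suffice without recourse. At any single moment, however, a simple graph needs only $\Delta+1$ colors [Viz64]. Two lines of work have removed this factor of two, each by relaxing the problem.

**Fewer colors without deletions.** With insertions only, the problem is online edge coloring. Bar-Noy, Motwani, and Naor [BMN92] conjectured that $(1+o(1))\Delta$ colors suffice for $n$-vertex graphs with $\Delta=\omega(\log n)$. After partial results, including [CPW19, KLSST22], this was proved by Blikstad, Svensson, Vintan, and Wajc [BSVW24]. The same authors later gave a deterministic algorithm for this range, and a randomized one for $\Delta=\omega(\sqrt{\log n})$ [BSVW25]. These analyses use that a vertex sees at most $\Delta$ edges in the entire execution.

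**Fewer colors with recourse.** Bhattacharya, Grandoni, and Wajc [BGW21] handle deletions with $(1+\varepsilon)\Delta$ colors and $\mathrm{poly}(1/\varepsilon)$ expected recourse, for large $\Delta$. Bhattacharya, Costa, Panski, and Solomon [BCPS24] achieve $\mathrm{poly}(1/\varepsilon)$ update time. So does the recent algorithm of Ghaffari and Peng [GP26], which uses dynamic splitting and the Lovász Local Lemma. These algorithms recolor edges.

Together, the two lines of work leave the following question.

> *Can a graph with edge insertions and deletions be colored with $(1+o(1))\Delta$ colors, or even with fewer than $2\Delta-1$, without any recourse?*

### 1.1 Our Contributions

Throughout, $\Delta$ is known and the adversary is *oblivious*: the update sequence is fixed in advance and revealed one update at a time. An algorithm *refuses* an edge if it leaves it uncolored.

**Contribution 1: Edge coloring without recourse.** Our main result shows that recourse is unnecessary.

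**Theorem 1.** *For every $\varepsilon>0$ there are $c,\Delta_0>0$ and a randomized algorithm without recourse with the following guarantee. On any dynamic simple graph of maximum degree at most $\Delta$, where $\Delta\ge\Delta_0$, it uses $\lceil(1+\varepsilon)\Delta\rceil$ colors and refuses each inserted edge with probability at most $\exp(-c\Delta)$.*

Refused edges can be colored greedily with extra colors. At any given time, an extra color is then in use with probability at most $n\Delta\exp(-c\Delta)$, however long the sequence is. A union bound over the updates extends the conjecture of [BMN92] to deletions.

**Corollary 2.** *For $\Delta=\omega(\log n)$ and $n^{O(1)}$ updates, there is a randomized algorithm without recourse that, with high probability, colors all edges using $(1+o(1))\Delta$ colors.*

For constant $\varepsilon$, an update takes an expected constant number of operations on real numbers (Section 6.2).

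**Contribution 2: Lists and hypergraphs.** Theorem 1 is a special case of a dynamic version of the theorems of Pippenger and Spencer [PS89] and Kahn [Kah96]. A hypergraph has *rank $k$* if every edge has between $2$ and $k$ vertices. Its *codegree* is the largest number of edges that contain two given vertices.

**Theorem 3.** *For every $\varepsilon>0$ and $k\ge2$ there are $c,\delta,\Delta_0>0$ and a randomized algorithm without recourse with the following guarantee. Let $\Delta\ge\Delta_0$. Suppose a dynamic hypergraph of rank $k$ always has maximum degree at most $\Delta$ and codegree at most $\delta\Delta$, and each edge arrives with a list of at least $(1+\varepsilon)\Delta$ colors. Then the algorithm properly colors edges from their lists, and refuses each edge with probability at most $\exp(-c\Delta)$.*

With $k=2$, this covers Clos networks in which no pair of outer switches carries more than $\delta\Delta$ connections at once.

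The failure probability in Theorem 3 is optimal up to the value of $c$, and randomization is necessary. Lower bounds for online list edge coloring appear in [BSVW25]; we include a short proof of the form we need.

**Theorem 4.** *Let $\Delta\ge2$, and consider any online algorithm that receives lists of size $2\Delta-2$. There are insertion-only sequences on forests of maximum degree $\Delta$ on which:*

1. *some fixed edge is refused with probability at least $2^{-5\Delta}$;*
2. *at least one edge is refused with probability $1-o(1)$, if $n$ vertices are allowed and $\Delta\le\frac15\log_2 n$;*
3. *an edge is refused, if the algorithm is deterministic.*

**Contribution 3: Rounding fractional matchings under deletions.** The upper bounds follow from a statement about a single color. Suppose each edge arrives with a weight $x_e\ge0$. Call the weights *$\delta$-spread* if, at all times, the present edges containing any one vertex have total weight at most $1$, and those containing any two given vertices have total weight at most $\delta$.

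**Theorem 5.** *For every $\varepsilon>0$ and $k\ge2$ there are $\delta>0$ and a randomized algorithm that maintains a matching in any dynamic hypergraph of rank $k$ with $\delta$-spread weights. Edges join the matching only when inserted and leave it only when deleted. Each edge $e$ joins with probability at least $(1-\varepsilon)x_e$.*

**Limitations.** For fixed $k$, our $\Delta_0$ and $1/\delta$ are $\exp(\exp(O(1/\varepsilon)))$. The $o(1)$ term in Corollary 2 is therefore much larger than in the insertion-only results. Also, Theorem 4 uses lists. For a common palette, we do not determine whether the deterministic algorithm or the $\sqrt{\log n}$ threshold of [BSVW25] extends to deletions.

**Outline.** Section 2 explains the approach. Section 3 gives the core algorithm, for bounded degree. Section 4 proves Theorem 4, Section 5 proves Theorem 5, and Section 6 proves the coloring results. Appendix A discusses further related work.

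## 2 Background and Technical Overview

### 2.1 Notation

The hypergraph starts empty, and each of finitely many steps inserts or deletes one edge. Every insertion creates a new edge, even if the same vertex set was inserted before. *Time $t$* is the moment after step $t$. We write $t_e$ for the time just before $e$ is inserted.

### 2.2 Local Martingales in Online Edge Coloring

The rest of this section is informal and considers one color in a graph.

In the algorithms of [BSVW24, BSVW25], an arriving edge $e=uv$ takes the color with probability about $P_e=\frac{1-\varepsilon}{\Delta}w_uw_v$, where

$$w_u=\prod_{f\ni u}\frac{1-X_f}{1-P_f}$$

and $X_f$ indicates that the earlier edge $f$ took the color. The weight $w_u$ vanishes once the color is used at $u$, and it is a martingale.

Blikstad ⓡ Maus ⓡ de Vos [BMV26] turn this into a distributed algorithm by exploiting its locality. The probability $P_e$ can be computed in retrospect, when $e$ arrives, from records stored on adjacent edges. Moreover, each martingale in the analysis is moved by only a few nearby edges, so edges that touch no common martingale can be processed in parallel. Our martingales are also local, which gives *independence*: martingales that are moved by disjoint sets of edges can be multiplied.

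The weights $w_u$ themselves do not suit deletions. One could drop the factor of a deleted edge. But suppose $u$ sees a sliding window of $\Delta$ edges and the color stays free at $u$. A steady weight would have to satisfy $w\approx\exp((1-\varepsilon)w)$, which has no solution for small $\varepsilon$. So the weight blows up.

### 2.3 Separating the State from the Signal

Suppose each edge should be matched with probability $m$. Then $u$ should be free with probability $p_u=1-m\deg(u)$. The natural rule, as in [KLSST22], matches an edge $uv$ with two free endpoints with probability $m/(p_up_v)$. This is correct if the states of $u$ and $v$ are independent. However, the state of $u$ depends on the states of its past neighbors, and correlations can be passed on for arbitrarily long.

We therefore hide the state of a vertex from its neighbors. They see only a random bit, its *signal*. To define it, we write

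$$\mathbf 1[u\text{ is free}]=p_u+\text{noise}+\text{drift}.$$

The noise is a martingale moved only by the coins of edges at $u$. The drift records how far the signals that $u$ received were from their means. We draw the signal with probability roughly $p_u+\text{noise}$ and discard the drift. We also skip any noise term that could take this probability out of range, which preserves the martingale property.

Signals computed from disjoint sets of coins are then exactly independent, *whatever has gone wrong elsewhere*. A vertex that receives independent signals has small drift, so its own signal is almost always truthful. An untruthful signal may cost a matched edge, but it does not affect independence. Hence the analysis needs no induction on accumulated error.

### 2.4 Long Histories and Short Cycles

Two obstacles remain. First, a vertex has unboundedly many past edges. We show that a bounded set of them, its *ancestors*, carries almost all the influence on its state. These need not be the most recent edges, because a long-lived edge preserves information about the moment of its insertion.

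Second, short cycles make ancestor sets overlap. Following Kulkarni, Liu, Sah, Sawhney, and Tarnawski [KLSST22], we subsample so that the relevant neighborhood is usually a tree. Finally, we pass from matchings to colorings with the reduction of Cohen, Peng, and Wajc [CPW19], which was extended to lists in [BSVW24].

## 3 A Matching Algorithm Driven by Local Martingales

Fix $k\ge2$ and $0<\varepsilon\le1/5$. Set

$$\Lambda=\varepsilon^{-k},\qquad \gamma=\frac{\varepsilon}{5k\Lambda},\qquad d=\left\lceil\frac{64\Lambda^3}{\gamma^3}\right\rceil,\qquad q=\varepsilon\exp(-2/\varepsilon).$$

Let $h$ be the least positive integer such that

$$\kappa:=2\Lambda(1-q)^{h-1}\le\frac{\gamma^2}{32\Lambda^3}.$$

In this section the input is a fixed dynamic hypergraph of rank $k$ and maximum degree at most $d$.

**Definition 6 (Ancestors).** The set $A_j(u,t)$ consists of the last edges of all sequences $f_1,\dots,f_\ell$ with $1\le\ell\le j$ in which every $f_i$ contains $u$, the edge $f_1$ is present at time $t$, and $f_{i+1}$ is present at time $t_{f_i}$.

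Note that $g\in A_h(u,t)$ implies $A_h(u,t_g)\subseteq A_{2h}(u,t)$.

**Definition 7 (Clean and good).** A pair $(u,t)$ is *clean* if the sets $A_h(v,t_f)$, indexed by $f\in A_{2h}(u,t)$ and $v\in f\setminus\{u\}$, are pairwise disjoint and contain no edge through $u$. An edge $e$ is *good* if $(u,t_e)$ is clean for every $u\in e$, and the sets $A_h(u,t_e)$, $u\in e$, are pairwise disjoint.

We prove the following.

**Theorem 8.** *Algorithm 1 below maintains a matching without recourse. Every good edge joins it with probability at least $(1-2\varepsilon)/d$.*

### 3.1 Warm-Up: A Single Vertex

A vertex is either *free* or *held* by one present edge that contains it. When an edge is inserted, it may *call* some of its vertices. A free vertex that is called becomes held by that edge, and a held vertex ignores the call. When an edge is deleted, the vertices it holds become free. Initially all vertices are free.

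Define

$$m=\frac{1-\varepsilon}{d},\qquad p_u(t)=1-m\deg_u(t)\ge\varepsilon,\qquad r_{u,f}=\frac{m}{p_u(t_f)}\le\frac1{\varepsilon d}\le\frac12 .$$

In the *reference chain* of $u$, each edge $f\ni u$ calls $u$ independently with probability $r_{u,f}$. By induction on time, each present edge holds $u$ with probability $p_u(t_f)r_{u,f}=m$, and $u$ is free at time $t$ with probability $p_u(t)$.

Fix $u$ and a target time $t$, and write $r_f=r_{u,f}$. Sums over $f$ range over edges $f\ni u$ with $t_f<t$. For $s\le t$, let $\varphi_s(z)$ be the probability that the reference chain is free at time $t$ when started in state $z$ at time $s$. The *influence* of $f$ is

$$a_f=a_f(u,t):=\varphi_{t_f+1}(\text{held by }f)-\varphi_{t_f+1}(\text{free})\in[-1,1].$$

It depends only on the first $t$ updates.

**Lemma 9 (Decomposition).** *Consider arbitrary calls, and let $z_s$ be the resulting state of $u$ at time $s$. Let $\sigma_f$ indicate that $u$ is free at time $t_f$, and let $X_f$ indicate that $u$ becomes held by $f$. For all $s\le t$,*

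$$\varphi_s(z_s)=p_u(t)+\sum_{f:\,t_f<s}(X_f-r_f\sigma_f)\,a_f .$$

*For $s=t$, the left side is the indicator that $u$ is free at time $t$.*

*Proof.* We have $\varphi_0(\text{free})=p_u(t)$. The value $\varphi_s(z_s)$ does not change in a step whose transition is deterministic. Every other step inserts an edge $f\ni u$ while $u$ is free. Such a step changes the value from $\varphi_{t_f+1}(\text{free})+r_fa_f$ to $\varphi_{t_f+1}(\text{free})+X_fa_f$. ∎

To bound the influences, start two copies of $u$ at time $t_f+1$, one free and one held by $f$, and give them the same later calls. Say that $f$ is *undecided at $t$* if the copies are never both free at a time in $[t_f+1,t]$. Let $\pi_f(t)$ be the probability of this under the reference calls. Once both copies are free, they agree forever. Hence $|a_f|\le\pi_f(t)$.

**Lemma 10 (Short memory).**

$$\sum_f r_f\,\pi_f(t)\le2\Lambda\qquad\text{and}\qquad\sum_{f\notin A_h(u,t)}r_f\,\pi_f(t)\le\kappa .$$

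*Proof.* Until both copies are free, each call is relevant to at most one of them. So $\pi_f(t)$ is unchanged if the copies receive independent calls.

Now run two independent reference chains from time $0$. Let $E_f$ be the event that both are free at time $t_f$, the edge $f$ calls only the first, and they are not both free again up to time $t$. Then

$$\Pr[E_f]=p_u(t_f)^2\,r_f(1-r_f)\,\pi_f(t)\ge\frac{r_f\pi_f(t)}{2\Lambda}.$$

On $E_f$, the last time up to $t$ at which both chains are free is $t_f$. The events $E_f$ are therefore disjoint, which gives the first bound.

For the second bound, we search backwards for this last time. Put $\tau_0=t$. If both chains are free at $\tau_i$, stop. Otherwise, let $g_{i+1}$ be the oldest edge that holds one of them at $\tau_i$, and put $\tau_{i+1}=t_{g_{i+1}}$. That chain is held throughout $(\tau_{i+1},\tau_i]$ and is free at $\tau_{i+1}$. So the search stops exactly at the last common free time. Since $g_i\in A_i(u,t)$, the event $E_f$ with $f\notin A_h(u,t)$ implies that the search does not stop at any of $\tau_0,\dots,\tau_h$.

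Suppose it does not stop at $\tau_i$, where $i\ge1$. Condition on $\tau_i=s'$ and on both trajectories from time $s'$ onwards; these trajectories determine the event $\tau_i=s'$. One chain is free at $s'$. The other is held by $g_{i+1}$, which fixes $s=\tau_{i+1}$. By independence and the Markov property, the former chain is also free at $s$ with probability

$$\Pr[\text{free at }s\mid\text{free at }s']\ge\Pr[\text{free at }s\text{ and }s']\ge\varepsilon\Big(1-\frac1{\varepsilon d}\Big)^d\ge q .$$

The middle inequality holds because a chain that is free at $s$ can be held at $s'$ only after a later call from one of the at most $d$ edges present at $s'$.

Thus the search passes $\tau_h$ with probability at most $(1-q)^{h-1}$. This bounds $\sum_{f\notin A_h(u,t)}\Pr[E_f]$ and gives the second claim. ∎

### 3.2 The Algorithm

For $u\in e$, define

$$\tilde p_{u,e}=\frac{p_u(t_e)+\gamma}{1+2\gamma}\ge\varepsilon,\qquad \theta_{u,e}=\frac{r_{u,e}}{\prod_{v\in e\setminus\{u\}}\tilde p_{v,e}} .$$

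These satisfy

$$r_{u,e}\le\theta_{u,e}\le\Lambda r_{u,e}\qquad\text{and}\qquad\theta_{u,e}\le\Lambda/d\le\gamma/2. \tag{1}$$

> **Algorithm 1.** When an edge is deleted, it leaves the matching and releases the vertices it holds. When an edge $e$ is inserted:
>
> 1. **Forecast.** For each $u\in e$, start with $Y=p_u(t_e)$ and go through the edges $f\in A_h(u,t_e)$ from oldest to newest. Let $a=a_f(u,t_e)$. If both $Y-B_{u,f}\,a$ and $Y+(1-B_{u,f})\,a$ lie in $[-\gamma,1+\gamma]$, add $(X_{u,f}-B_{u,f})\,a$ to $Y$. Otherwise skip $f$. Call the result $Y_{u,e}$.
> 2. **Signal.** For each $u\in e$, use fresh randomness to draw a bit $b_{u,e}$ that equals $1$ with probability $(Y_{u,e}+\gamma)/(1+2\gamma)$.
> 3. **Call.** Draw a *coin* $U_e$ uniformly from $[0,1]$. The edge $e$ calls $u$ if $U_e\le\theta_{u,e}$ and $b_{v,e}=1$ for all $v\in e\setminus\{u\}$.
> 4. **Record.** For each $u\in e$, let $X_{u,e}$ indicate that $e$ now holds $u$, and let
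> $$B_{u,e}=\mathbf 1[u\text{ was free at }t_e]\cdot\theta_{u,e}\prod_{v\in e\setminus\{u\}}b_{v,e}.$$
> 5. **Match.** The edge $e$ joins the matching if it holds all its vertices.

Forecasts always lie in $[-\gamma,1+\gamma]$, so Step 2 is well defined. A vertex is held by at most one edge, so the output is a matching. An edge outside the matching may still hold some of its vertices.

Observe that $B_{u,e}$ is the conditional expectation of $X_{u,e}$ given everything drawn before $U_e$.

### 3.3 Signals are Independent

**Lemma 11 (Independence).** *Let $\mathcal S$ be a set of pairs $(v,e)$ with $v\in e$, and let $\mathcal U$ be a set of edges. Suppose that $\mathcal U$ and the sets $A_h(v,t_e)$, $(v,e)\in\mathcal S$, are pairwise disjoint. Then the signals $b_{v,e}$, $(v,e)\in\mathcal S$, and the coins $U_f$, $f\in\mathcal U$, are mutually independent. Moreover, $\Pr[b_{v,e}=1]=\tilde p_{v,e}$.*

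*Proof.* Expose the random draws of the algorithm one at a time, in the order in which they are made.

Fix $(v,e)\in\mathcal S$. As the update sequence is fixed, the set $A_h(v,t_e)$ and the numbers $a_f(v,t_e)$ are deterministic. In the analysis, we may therefore carry out the computation of $Y_{v,e}$ during the run, processing each $f$ when $U_f$ is drawn.

Consider the process that equals $(Y+\gamma)/(1+2\gamma)$ for the current value of $Y$, and that becomes $b_{v,e}$ once this bit is drawn. Whether $f$ is skipped is determined before $U_f$ is drawn, and $X_{v,f}-B_{v,f}$ has conditional mean zero. So the process is a bounded martingale. It starts at $\tilde p_{v,e}$, and moves only at the draw of $b_{v,e}$ and at the coins of $A_h(v,t_e)$.

For $f\in\mathcal U$ and an interval $I_f\subseteq[0,1]$, consider the martingale that equals the length $|I_f|$ until $U_f$ is drawn, and $\mathbf 1[U_f\in I_f]$ afterwards.

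By disjointness, at most one of these martingales moves at any draw. Their product is therefore a martingale. The same holds after replacing $\mathcal S$ by any subset $\mathcal S'$, so

$$\mathbb E\Big[\prod_{(v,e)\in\mathcal S'}b_{v,e}\prod_{f\in\mathcal U}\mathbf 1[U_f\in I_f]\Big]=\prod_{(v,e)\in\mathcal S'}\tilde p_{v,e}\prod_{f\in\mathcal U}|I_f| .$$

Since the signals are bits, these identities determine the joint distribution by inclusion–exclusion. ∎

### 3.4 Signals are Accurate

**Lemma 12 (Accuracy).** *If $u\in e$ and $(u,t_e)$ is clean, then*

$$\Pr[b_{u,e}=1\text{ and }u\text{ is not free at }t_e]\le3\gamma .$$

*Proof.* Put $t=t_e$, $R=A_h(u,t)$ and $R^+=A_{2h}(u,t)$. We use the notation of Section 3.1 for the actual run, and drop the subscript $u$.

By cleanness and Lemma 11, the following variables are mutually independent: the coins of all edges through $u$, and the signals $b_{v,f}$ with $f\in R^+$ and $v\in f\setminus\{u\}$. For $f\in R^+$, let

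$$Z_f=\prod_{v\in f\setminus\{u\}}\frac{b_{v,f}}{\tilde p_{v,f}} .$$

Then $0\le Z_f\le\Lambda$, $\mathbb E Z_f=1$, and $B_f=r_f\sigma_fZ_f$.

**An ideal run.** For $f\in R^+$, let the *ideal call* of $f$ be its actual call to $u$. For $f\notin R^+$, let the ideal call be made if $U_f\le r_f$. The ideal calls are independent with probabilities $r_f$, so they generate the reference chain. Let $\sigma'_f$ indicate that this chain is free at time $t_f$. We claim that

$$\Pr[\sigma_g\ne\sigma'_g]\le\Lambda\kappa\qquad\text{for every }g\in R. \tag{2}$$

To see this, replace the ideal calls by the actual ones, one at a time, from oldest to newest. If $\sigma_g\neq\sigma'_g$, then the replacement at some edge $f$ changes the state at time $t_g$. This has two consequences.

- The two calls of $f$ differ. So $f\notin R^+$, and hence $f\notin A_h(u,t_g)$. Also, one of the calls is made, so $U_f\le\Lambda r_f$ by (1).
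- The edge $f$ is undecided at $t_g$ under the ideal calls of later edges.

The second event has probability $\pi_f(t_g)$ and is independent of $U_f$. Summing over $f\notin A_h(u,t_g)$ and applying Lemma 10 gives (2).

**The drift is small.** Consider the forecast without skipping,

$$Y_s=p_u(t)+\sum_{f\in R:\,t_f<s}(X_f-B_f)a_f .$$

By Lemma 9, with all sums restricted to $t_f<s$,

$$\varphi_s(z_s)-Y_s=\sum_{f\notin R}(X_f-r_f\sigma_f)a_f+\sum_{f\in R}r_f(\sigma_f-\sigma'_f)(Z_f-1)a_f+\sum_{f\in R}r_f\sigma'_f(Z_f-1)a_f .$$

By (1) and Lemma 10, the absolute values of all terms of the first sum have expected total at most $2\Lambda\kappa$. By (2) and Lemma 10, the corresponding total for the second sum is at most $2\Lambda^3\kappa$. By Markov's inequality, the two totals together exceed $\gamma/4$ with probability at most $16\Lambda^3\kappa/\gamma\le\gamma/2$.

For the third sum, expose only the independent variables listed at the start of the proof, edge by edge. Then $\sigma'_f$ is known before $Z_f$ is exposed, so the sum is a martingale in $s$. Its variance is at most

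$$\Lambda\sum_{f\in R} r_f^2a_f^2\le\Lambda\cdot\frac\Lambda d\cdot2\Lambda .$$

By Doob's maximal inequality, its absolute value ever exceeds $\gamma/4$ with probability at most $32\Lambda^3/(d\gamma^2)\le\gamma/2$. Hence, with probability at least $1-\gamma$,

$$|\varphi_s(z_s)-Y_s|\le\gamma/2\qquad\text{for all }s\le t. \tag{3}$$

**No nonzero term is skipped.** Assume (3), and go through $f\in R$ in order. Inductively, the algorithm's current value is $Y_{t_f}$. If $\sigma_f=0$, then $X_f=B_f=0$ and the term of $f$ is zero. If $\sigma_f=1$, then for $x\in\{0,1\}$,

$$Y_{t_f}+(x-B_f)a_f=\big(\varphi_{t_f+1}(\text{free})+xa_f\big)+(r_f-B_f)a_f+\big(Y_{t_f}-\varphi_{t_f}(\text{free})\big).$$

The first summand lies in $[0,1]$. The other two each have absolute value at most $\gamma/2$, by (1) and (3). So $f$ is not skipped.

Thus (3) implies $Y_{u,e}=Y_t$. If in addition $u$ is not free at time $t$, then $Y_{u,e}\le\gamma/2$, and the signal equals $1$ with conditional probability at most $2\gamma$. Adding the probability that (3) fails proves the lemma. ∎

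### 3.5 Proof of Theorem 8

Let $e$ be good, and put $P=\prod_{u\in e}\tilde p_{u,e}\ge1/\Lambda$. By Lemma 11, all signals of $e$ equal $1$ with probability $P$. By Lemma 12, all signals equal $1$ and all vertices of $e$ are free with probability at least

$$P-3k\gamma\ge(1-3\varepsilon/5)P.$$

In that case, $e$ joins the matching if the fresh coin satisfies $U_e\le\min_{u\in e}\theta_{u,e}$. For each $u\in e$,

$$\theta_{u,e}P=m\cdot\frac{\tilde p_{u,e}}{p_u(t_e)}\ge(1-2\gamma)m .$$

So $e$ joins with probability at least $(1-3\varepsilon/5)(1-2\gamma)m\ge(1-2\varepsilon)/d$. ∎

## 4 Lower Bounds for List Edge Coloring

*Proof of Theorem 4.* Take disjoint color sets $C_u$ and $C_v$ of size $2\Delta-2$. Insert a star with center $u$ and $\Delta-1$ edges, all with list $C_u$. Insert a disjoint star with center $v$ in the same way, using $C_v$. Finally, insert $uv$ with list $C'_u\cup C'_v$, where $C'_u\subseteq C_u$ and $C'_v\subseteq C_v$ are independent, uniformly random subsets of size $\Delta-1$.

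Suppose no star edge is refused. With probability at least $2^{-4\Delta}$, the sets $C'_u$ and $C'_v$ are exactly the colors used on the two stars, and then $uv$ must be refused. So one of the $2\Delta-1$ edges is refused with probability at least $2^{-4\Delta}/(2\Delta)\ge2^{-5\Delta}$. Averaging over the lists gives the first claim.

For the second claim, use $\lfloor n/(2\Delta)\rfloor$ disjoint copies with independent lists. Given the past, each copy causes a refusal with probability at least $2^{-4\Delta}\ge n^{-4/5}$. Again we average over the lists.

For the third claim, simulate the algorithm and let $C'_u$ and $C'_v$ be the colors it uses. ∎

## 5 Dynamic Rounding of Fractional Matchings

We prove Theorem 5 with loss $5\varepsilon$, which suffices after rescaling. We keep the parameters of Section 3 and add

$$\lambda=(1-\varepsilon)d,\qquad L=\left\lceil\frac{4(kd)^{3h}}{\varepsilon}\right\rceil,\qquad\delta=\frac{\varepsilon}{2d(kL)^2}.$$

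**The algorithm.** Each inserted edge $e$ is *sampled* independently with probability $\lambda x_e\le d\delta<1$. A sampled edge is *admitted* if each of its vertices lies in fewer than $d$ sampled edges present at time $t_e$. The admitted edges form a dynamic hypergraph $H$ of maximum degree at most $d$. We run Algorithm 1 on $H$ with independent randomness.

**Lemma 13.** *Given that $e$ is sampled, it is admitted and good in $H$ with probability at least $1-2\varepsilon$.*

*Proof.* The number of sampled edges at a vertex at time $t_e$ has mean and variance at most $\lambda$. By Chebyshev's inequality, $e$ fails to be admitted with probability at most $k/(\varepsilon^2d)\le\varepsilon$.

**Exploring the past.** A *query* $(v,s)$ inspects, one at a time, the edges through $v$ that are present at time $s$ and have not been inspected before. It *discovers* those that are sampled.

Start with the queries $(u,t_e)$, $u\in e$, at level $1$. When a query at level $\ell<3h$ discovers $f$, create the queries $(v,t_f)$, $v\in f$, at level $\ell+1$. Process the queries level by level. Every ancestor occurring in the definition of $e$ being good is reached from $e$ by at most $3h$ such backward steps along sampled edges, and is therefore discovered.

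Given the earlier queries, a query discovers at most $d$ edges in expectation. So the expected number of discovered edges is at most $\sum_{\ell=1}^{3h}(kd)^\ell\le2(kd)^{3h}$. We abort once $L$ edges are discovered, which happens with probability at most $\varepsilon/2$.

Call a vertex *known* if it lies in $e$ or in a discovered edge. Before aborting, there are at most $kL$ queries and at most $kL$ known vertices. An edge inspected by $(v,s)$ is *dangerous* if, at that moment, it contains a known vertex other than $v$.

Since the weights are $\delta$-spread, the dangerous edges of one query have total weight at most $kL\delta$. Each inspected edge $f$ is sampled with conditional probability at most $dx_f$. So a dangerous edge is discovered with probability at most $(kL)^2d\delta=\varepsilon/2$.

**A tree makes $e$ good.** Suppose $e$ is admitted, we do not abort, and no dangerous edge is discovered. Then each discovered edge meets the previously known vertices in exactly one vertex. So the vertex–edge incidence graph of $e$ and the discovered edges is a tree.

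Let $u\in e$, $f\in A_{2h}(u,t_e)$, $v\in f\setminus\{u\}$ and $g\in A_h(v,t_f)$, with ancestors taken in $H$. As $g$ is older than $f$, the sequence $u,f,v,g$ is a path in this tree. Paths in a tree are unique, so $u$ and $g$ determine the pair $(f,v)$, and $u\notin g$. Hence $(u,t_e)$ is clean.

Likewise, for $g\in A_h(u,t_e)$ the path $e,u,g$ shows that $g$ determines $u$. Hence $e$ is good. ∎

*Proof of Theorem 5.* Conditioned on all sampling decisions, $H$ is a fixed input, so Theorem 8 applies. By Lemma 13, the edge $e$ joins the matching with probability at least

$$\lambda x_e\cdot(1-2\varepsilon)\cdot\frac{1-2\varepsilon}{d}\ge(1-5\varepsilon)x_e .\qquad∎$$

## 6 Dynamic Edge Coloring

We use the following concentration inequality.

**Lemma 14 (Self-bounding functions [BLM00]).** *Let $Q\ge0$ be a function of finitely many independent random variables. Suppose there are functions $Q_i$, not depending on the $i$-th variable, with $0\le Q-Q_i\le1$ and $\sum_i(Q-Q_i)\le Q$. Then $\Pr[Q\le\mathbb EQ-y]\le\exp(-y^2/(2\,\mathbb EQ))$ for all $y>0$.*

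### 6.1 Main Result

*Proof of Theorem 3.* We may assume that $\varepsilon\le1$ and that all lists are finite. Put $\eta=\varepsilon/10$ and $D_i=(1-\eta)^i\Delta$. Let $J$ be least with $D_J\le\eta\Delta/k$. Then $D_J\ge\eta\Delta/(2k)$, and $J$ depends only on $\varepsilon$ and $k$. Let $\delta_0$ be given by Theorem 5 for loss $\eta$, and set $\delta=\delta_0\eta/(2k)$.

**Splitting the colors.** Each color is independently assigned a *phase* when it is first seen. It gets phase $i\in\{0,\dots,J-1\}$ with probability

$$\frac{(1+6\eta)\,\eta D_i}{(1+\varepsilon)\Delta},$$

and phase $J$ with probability $3\eta/(1+\varepsilon)$. Otherwise it is unused. As $\sum_i\eta D_i\le\Delta$, these probabilities sum to at most $1$.

We refuse an edge at once unless its list has at least $(1+5\eta)\eta D_i$ colors of each phase $i<J$, and at least $2\eta\Delta$ colors of phase $J$. By Chernoff bounds, this refusal has probability at most $(J+1)\exp(-\Omega_{\varepsilon,k}(\Delta))$.

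**Processing an edge.** Each color $\alpha$ of a phase below $J$ has its own independent instance of Theorem 5, with matching $M_\alpha$. An inserted edge $e$ goes through the phases $i=0,1,\dots,J$ until it is colored or refused.

1. If letting $e$ enter phase $i$ would give some vertex more than $D_i$ present edges that entered phase $i$, we refuse $e$. Otherwise, $e$ *enters* phase $i$.
2. If $i<J$, we insert $e$ with weight $1/D_i$ into the instance of every phase-$i$ color in its list. If some of these instances match $e$, it receives one of their colors.
3. If $i=J$, then $e$ receives a phase-$J$ color from its list that no adjacent present edge uses.

A deleted edge is deleted from all instances into which it was inserted.

By Step 1 and the bound $\delta\Delta/D_i\le\delta_0$, the weights in every instance are $\delta_0$-spread. In Step 3, at most $kD_J\le\eta\Delta$ colors are excluded, so a color is available. The coloring is thus proper, and no color is ever changed.

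**Refusals are rare.** Step 1 never refuses an edge in phase $0$. Fix $i<J$, a vertex $u$ and a time $t$. Condition on the phases of all colors and on the randomness of all instances of earlier phases. This fixes the inputs of the phase-$i$ instances, and these instances remain independent. It also fixes the set $F$ of edges at $u$ that are present at time $t$ and entered phase $i$. We have $|F|\le D_i$.

An edge of $F$ is matched by no phase-$i$ instance with probability at most

$$\Big(1-\frac{1-\eta}{D_i}\Big)^{(1+5\eta)\eta D_i}\le\exp\big(-\eta(1+3\eta)\big)\le1-\eta-2\eta^2 ,$$

where we used $\eta\le1/10$.

Let $Q$ count the edges of $F$ that are matched by some phase-$i$ instance, and let $Q_\alpha$ be the same count with instance $\alpha$ ignored. Since $M_\alpha$ contains at most one edge of $F$, we have $0\le Q-Q_\alpha\le1$. Moreover, $\sum_\alpha(Q-Q_\alpha)$ counts the edges matched exactly once, so it is at most $Q$.

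We have $|F|-\mathbb EQ\le D_{i+1}-2\eta^2D_i$ and $\mathbb EQ\le D_i$. Lemma 14 therefore gives

$$\Pr\big[|F|-Q>D_{i+1}\big]\le\exp(-2\eta^4D_i).$$

If Step 1 refuses $e$ in phase $i+1$, then this event occurs at time $t_e+1$ for some $u\in e$. Altogether, $e$ is refused with probability at most

$$(J+1)\exp(-\Omega_{\varepsilon,k}(\Delta))+Jk\exp(-2\eta^4D_J).$$

This is at most $\exp(-c\Delta)$ for suitable $c$ and $\Delta_0$. ∎

*Proof of Theorem 1 and Corollary 2.* A simple graph has codegree at most $1$, which is at most $\delta\Delta$ once $\Delta\ge1/\delta$. Theorem 1 is thus Theorem 3 with $k=2$ and identical lists.

If $\Delta=\omega(\log n)$, we can let $\varepsilon\to0$ so slowly that $\Delta\ge\Delta_0(\varepsilon)$ and $c(\varepsilon)\Delta=\omega(\log n)$. A union bound over the insertions gives Corollary 2. ∎

### 6.2 Update Time

**Proposition 15.** *Fix $\varepsilon$. After $O(\Delta)$ preprocessing, the algorithm of Theorem 1 takes $O(1)$ expected operations per update. Here an operation is an exact arithmetic operation or comparison on reals, a dictionary access, or a draw of a uniform or geometric random variable.*

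*Proof.* We assign the phases during preprocessing. Phase $i<J$ has $O(D_i)$ colors in expectation, and each of its instances samples an edge with probability $\lambda/D_i$. So $O(1)$ instances sample the edge in expectation, and we find them by geometric skips. Only these instances do any work at its insertion or deletion. In phase $J$, a random color is available with probability at least $1/2$.

In an instance, a vertex $u$ keeps the following data at time $t$:

- its number of sampled present edges;
- for each admitted present edge $f$, the sets $A_j(u,t_f)$ with $j<h$;
- for each $f\in A_h(u,t)$, the values $X_{u,f}$ and $B_{u,f}$;
- for each such $f$, the difference between the time-$t$ distributions of the reference chain started at time $t_f+1$ from "held by $f$" and from "free".

The last item is a vector with at most $d+1$ entries, and its entry at "free" is $a_f(u,t)$. All this data has constant size and can be advanced by one update in constant time. The set $A_h(u,t+1)$ contains nothing outside $A_h(u,t)$ except possibly the new edge, so a discarded record is never needed again. ∎

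## A Further Related Work

**Dynamic edge coloring.** Bhattacharya, Chakrabarty, Henzinger, and Nanongkai [BCHN18] maintain a $(2\Delta-1)$-edge coloring deterministically in $O(\log\Delta)$ time per update. For $(1+\varepsilon)\Delta$ colors, algorithms that recolor along Vizing chains achieve polylogarithmic update time with randomization [DHZ19, Chr23], and subpolynomial amortized update time deterministically [Chr26]. Kaplan, Naori, and Sadeh [KNS26] study dynamic edge coloring of forests.

**Irrevocable decisions under deletions.** Bansal and Kuszmaul [BK22] study two-choice load balancing in the same spirit: the adversary is oblivious, balls may be deleted, and no ball is moved. They show that deletions break the guarantees of the greedy rule, and give a different rule that tolerates them.
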